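\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\x}{\mathsf x}
\newcommand{\cE}{\mathcal E}
\newcommand{\Ber}{\mathrm{Ber}}

\begin{document}
\title[The Horton--Strahler number of Scheidegger's basins]{The Horton--Strahler number of Scheidegger's river basins: a strong Horton law and a limit law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In Scheidegger's model, rivers are the paths of coalescing simple random walks started from every point of a planar lattice. We find the limit law of the Horton--Strahler number of a large basin. For a basin conditioned to have height at least $t$, this number is within polynomially small total variation distance of $\lfloor\frac12\log_\lambda t+X\rfloor$, for a constant $\lambda$ and a continuous random variable $X$. We also prove the strong form of Horton's law with an exponential error term: streams of order $k$ have density $c\lambda^{-3k}(1+O(e^{-\gamma k}))$. The constant $\lambda$, and the law of $X$ up to a shift, are the same for every monotone rule for locating the channel heads.

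The main step is a spectral gap for the linearization of Horton pruning, which we realize as a killed Markov chain on the shapes of basins.
\end{abstract}
\maketitle

\section{Introduction}

Our aim is to find exact asymptotics for the Horton--Strahler number in a river network that fills the plane. This section describes the model, recalls earlier work, and states the main theorem.

Let $\mathbb V=\{(x,t)\in\Z^2:x+t\text{ even}\}$ and $o=(0,0)$. In Scheidegger's model \cite{Sch}, each site $v=(x,t)$ independently draws an arrow to its \emph{parent} $p(v)$, which is $(x-1,t+1)$ or $(x+1,t+1)$ with equal probability. The sites that drain through $v$ form an almost surely finite binary tree $T_v$, of height $h(v)$. The Horton--Strahler number $S(v)$ is the largest $k$ such that $T_v$ contains a subdivision of the complete binary tree of height $k$.

In practice, channel heads are located by some rule, such as a threshold on the drained area. We allow all rules of the following kind. Give the sites independent uniform labels in $[0,1]$, fix $\mu\in(0,1]$, and call a site \emph{marked} if its label is at most $\mu$. A \emph{pattern} is a finite tree of sites and arrows, some of whose sites may be required to be marked. Given a nonempty translation-invariant family of patterns, let $H$ be the set of sites $v$ such that one of them occurs within $T_v$. We call $H$ a \emph{monotone network}. Examples are $\mathbb V$, the set $\{v:|T_v|\ge a\}$, and the set $\Ber(\mu)$ of sites whose tree contains a mark.

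The \emph{Horton pruning} $\Phi H$ is the set of sites whose tree contains a site with two children in $H$. Write $H_k=\Phi^kH$. The \emph{order} $S^H(v)$ is the largest $k$ with $v\in H_k$, or $-1$ if $v\notin H$. Thus $S^{\mathbb V}=S$. A \emph{stream} of order $k$ is a maximal path of sites of order $k$. Let $N_k$ be the number of such streams per site, and let $L_k=\P(S^H(o)=k)/N_k$ be their mean length.

Horton \cite{Hor}, whose ordering was later modified by Strahler \cite{Str}, observed that $N_k$ and $L_k$ are nearly geometric in real rivers. Kovchegov \& Zaliapin \cite{KZ17,KZ20} distinguish increasingly precise forms of this law: convergence of $N_k^{1/k}$, of $N_k/N_{k+1}$, and of $R^kN_k$ to a positive limit for some $R$. We call the last one the strong law. For uniform binary trees it holds with $R=4$, by work of Shreve \cite{Shr}. Flajolet, Raoult \& Vuillemin \cite{FRV} and Kemp \cite{Kem} showed that the mean Horton--Strahler number of these trees is $\log_4n$ plus a periodic term, and Addario-Berry, Albenque, Donderwinkel \& Khanfir \cite{AADK} refined the underlying enumeration bijectively. For Galton--Watson trees, see Burd, Waymire \& Winn \cite{BWW} and the limit laws of Khanfir \cite{Kha}. All of these results rest on the independence of subtrees.

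In Scheidegger's model, neighbouring basins compete for space. Nguyen \cite{Ngu} studied the size of a basin, and Roy, Saha \& Sarkar \cite{RSS} did so for a related model. Saha \cite{Sah} found a continuum limit of the tree and raised the problem of Horton's law for such networks. Simulations by Dodds \& Rothman \cite{DR} give ratios of about $5.20$ for stream numbers and $3.00$ for lengths. We prove the following theorem.

\begin{thm}\label{thm:main}
There exist constants $\lambda>2^{1/3}$ and $\gamma,\xi>0$, and a random variable $X$ with continuous distribution function and exponential tails, such that every monotone network $H$ has a constant $c_H>0$ with the following properties.
\begin{enumerate}
\item[(a)] With absolute implied constants,
\[N_k=(c_H\lambda^k)^{-3}\big(1+O(e^{-\gamma k})\big)\qquad\text{and}\qquad L_k=\xi\,(c_H\lambda^k)^{2}\big(1+O(e^{-\gamma k})\big).
\]
\item[(b)] As $t\to\infty$,
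\[
\sum_{k\in\Z}\Big|\P\big(S^H(o)\ge k\,\big|\,h(o)\ge t\big)-\P\big(X+\log_\lambda(\sqrt t/c_H)\ge k\big)\Big|=O(t^{-\gamma}).
\]
\end{enumerate}
\end{thm}

Part (b) gives the analogue of the formula of \cite{FRV,Kem}. For a continuous $1$-periodic function $\psi$,
\[
\E[S(o)\mid h(o)\ge t]=\tfrac12\log_\lambda t+\psi(\tfrac12\log_\lambda t)+O(t^{-\gamma}).
\]
Part (a) shows that the refined Horton--Strahler number $\mathcal S$ of \cite{AADK} satisfies $\P(\mathcal S(T_o)\ge r)\asymp r^{-\log_2\lambda}$. We do not identify $\lambda$, which the simulations place near $1.73$. It would also be interesting to express $X$ as a function of the continuum tree of \cite{Sah}.

The proof compares $H$ with $\Ber(\mu)$ for small $\mu$, where changing $\mu$ amounts to changing scale. Sections~\ref{sec:scales} and~\ref{sec:resample} contain preliminary estimates. Section~\ref{sec:spine} shows that the difference between two networks is carried downstream by a killed Markov chain. Section~\ref{sec:memory} proves that this chain forgets its starting point exponentially fast, and Section~\ref{sec:comparison} makes the comparison. Several ideas are borrowed from other settings: quasi-multiplicativity and ratio limits for pivotal events \cite{Kes,GPS}, local surgery \cite{AG}, independence across annuli \cite{GM}, and squeezing a solution between members of a one-parameter family \cite{FM}.

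The rest of this section fixes notation. Row $t$ consists of the sites $(x,t)$. Distances are measured with $\|(x,t)\|=\max(|x|,|t|^{1/2})$. We put $Q(s)=\{v:\|v\|\le s\}$, and call its translates \emph{boxes of size $s$}. Paths follow arrows. A \emph{tributary} of a path $v_0,v_1,\dots$ is a child of some $v_n$, $n\ge1$, other than $v_{n-1}$. Sites are \emph{unrelated} if their trees are disjoint. The \emph{basin} of $v$ is the vertex set of $T_v$, and its \emph{shape} $\Gamma_v$ is the basin translated by $-v$. We write $\nu$ for the law of $\Gamma_o$. The \emph{variables} of a site are its arrow and its label. The letters $c,C$ denote positive constants that may change from line to line.

\section{The scale of a network}\label{sec:scales}

A random set $Y$ of sites is \emph{local} if the event $v\in Y$ depends only on $v$ and the labelled tree $T_v$. It is \emph{stationary} if this rule is translation invariant, and then $\rho(Y)=\P(o\in Y)$ is its density. A \emph{network} is a stationary local set $H$ of positive density with $p(H)\subset H$. Its \emph{sources} and \emph{confluences} are its sites with no child and with two children in $H$, respectively. A site of $H$ has one child in $H$ on average, so sources and confluences have the same density $N(H)$. The \emph{scale} of $H$ is
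\[
\ell(H)=N(H)^{-1/3}.
\]
Note that $N_k=N(H_k)$.

We use three standard tools. First, the number $W_t$ of sites of $T_o$ in row $-t$ is a lazy simple random walk, started at $1$ and absorbed at $0$. Reflection gives $\P(W_t=j)=\frac j{t+1}\binom{2t+2}{t+1+j}4^{-t}$ for $j\ge1$. So, for $t\ge1$,
\begin{equation}\label{eq:W}
\P(h(o)\ge t)=\frac{2+O(1/t)}{\sqrt{\pi t}},\qquad \E W_t^2\le C\sqrt t,\qquad \E[1/W_t;W_t>0]\le C/t .
\end{equation}
For a stationary local set $Y$, it follows that
\begin{equation}\label{eq:bias}
\P(p^t(o)\in Y)=\E[W_t;o\in Y]\le C\big(\rho(Y)\sqrt t\big)^{1/2}.
\end{equation}
Second, paths cannot cross. If some path traverses a rectangle of width $s$ and duration $t$ from side to side, then the path from the middle of its first row reaches a side. So a traversal has probability at most $Ce^{-cs^2/t}$. We call this the \emph{barrier bound}. Third, Reimer's inequality \cite{Rei} states that, in a finite product space, the probability that several events occur for disjoint reasons is at most the product of their probabilities. By approximation, it applies to occurrences of patterns.

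\begin{lem}\label{lem:planar}
Let $Y$ be a local set of pairwise unrelated sites, with $a=\E|Y|<\infty$. Then $\E|Y|^2\le7a+a^2$, and hence $\P(Y=\emptyset)\le7/(7+a)$.
\end{lem}
\begin{proof}
Say that two disjoint trees touch if they contain neighbouring sites of a row. The touching relation on the trees of $Y$ is a planar graph, so at most $6|Y|$ ordered pairs touch. The event that $T_v$ equals a given tree depends only on the arrows of the possible children of its sites. For disjoint trees that do not touch, these events are independent. So the remaining ordered pairs of distinct points number at most $a^2$ on average.
\end{proof}

\begin{lem}\label{lem:basic}
Let $H$ be a network of scale $\ell$, and let $Y$ be a stationary local set.
\begin{enumerate}
\item[(a)] $\rho(H)\asymp1/\ell$, and a box of size $s\ge1$ meets $H$ with probability at most $Cs/\ell$.
\item[(b)] $\P(h(o)\ge t,\text{ and }T_o\text{ has no site of }Y\text{ in row }-t)\le C/(t\rho(Y))$.
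\item[(c)] Given all variables before the row of $v$, with probability at least $1/2$ the path from $v$ receives within $C\ell^2$ steps a tributary whose tree contains a site $u\in H$, with $T_u$ lying after the row of $v$.
\end{enumerate}
\end{lem}
\begin{proof}
Explore the box row by row, and follow the first site of $H$ found down to the last row. With probability at least $3/4$ it ends within $4s$ of the centre. So the box meets $H$ with probability at most $Cs\rho(H)$. By Lemma~\ref{lem:planar}, a box of size $2\ell$ contains a source with probability at least $c$, whence $\rho(H)\ge c/\ell$. Every site of $H$ is downstream of a source, so
\begin{equation}\label{eq:short}
\P(o\in H,\ h(o)<t)\le\lceil t\rceil N(H).
\end{equation}
Taking $t=\ell^2$ and using \eqref{eq:W} completes (a).

For (b), the sites of $T_o$ in row $-t$ are selected independently of their trees. Apply Lemma~\ref{lem:planar} and \eqref{eq:W}.

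For (c), take $t=\lceil C\ell^2\rceil$ so that $\{u\in H:h(u)<t\}$ has density at least $\rho(H)/2$. On the $t$-th row after $v$, this set is independent of the given variables. Let $K$ be a large constant. With probability at least $1/2$, the set has a site there at horizontal distance between $2K\ell$ and $3K\ell$ from $v$, while the path from $v$ has moved at most $K\ell$. The two paths then merge within $C\ell^2$ steps with probability at least $1/2$. Repeat this three times.
\end{proof}

Parts (a) and (c), with \eqref{eq:bias}, show that the intersection of two networks of scale at most $\ell$ has scale at most $C\ell$.

\begin{lem}\label{lem:prune}
For every network $H$, we have $2^{1/3}\le\ell(H_1)/\ell(H)\le C$ and $\ell(H_r)\ge c\,2^{r/3}e^{cr}\ell(H)$.
\end{lem}
\begin{proof}
A path that has received two tributaries in $H$ lies in $H_1$. This gives the upper bound, in the same way as for intersections. Write $N_i=N(H_i)$ and $\ell_i=\ell(H_i)$. The confluences of $H_i$ with exactly one child in $H_{i+1}$ have density $N_i-2N_{i+1}$, so $N_i\ge2N_{i+1}$.

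Let each site of $H_r$ send unit mass to the first site where its path receives a tributary in $H$, provided this happens within $C\ell_0^2$ steps. The senders to any one site lie on at most two paths. By Lemma~\ref{lem:basic}(c), confluences of $H$ with a child in $H_r$ thus have density at least $c/(\ell_r\ell_0^2)$. For a large constant $r$, we obtain
\[
N_0-2^rN_r\ge\sum_{i<r}(N_i-2N_{i+1})\ge\frac c{\ell_r\ell_0^2}-\frac1{\ell_r^3}\ge c'N_0 .
\]
Iterating this inequality proves the last bound.
\end{proof}

Now let $H$ be monotone. A \emph{witness} of order $0$ is an occurring pattern. A witness of order $k+1$ consists of a site and two witnesses of order $k$ rooted at its two children. Any witness may be prolonged along the path from its root. Then $H_k$ is the set of roots of witnesses of order $k$, which we also call witnesses for $H_k$. In particular, $H_k$ is monotone.

A box of size $K\ell(H)$ is covered by boundedly many sets that are single sites or meet $H$ with probability at most $1/2$. Reimer's inequality therefore gives the following, with constants depending only on $K$.
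\begin{equation}\label{eq:count}
\text{The largest number of disjoint witnesses for $H$ rooted in the box has an exponential tail.}
\end{equation}
Hence so does the number of confluences in the box. A witness of order $k$ contains $2^k$ disjoint patterns, so the largest order of a witness contained in the box has a doubly exponential tail.

Call a path in $Q(1.9s)\setminus Q(1.1s)$ of diameter at least $s/4$ a \emph{crossing} at scale $s$. An undirected path in a tree is the union of two directed ones. So, for large $s$, every tree that meets both $Q(s)$ and the complement of $Q(2s)$ contains a crossing.

\begin{lem}\label{lem:annulus}
\textup{(a)} The largest number of disjoint paths of diameter at least $s/4$ in $Q(3s)$ has an exponential tail, uniformly in $s$.

\textup{(b)} Let $H$ be a network. There is an event of probability at least $1-Ce^{-cs/\ell(H)}$, determined by the variables in $Q(2s)\setminus Q(s)$, on which every crossing has a site $u\in H$ upstream of its end, with $T_u\subset Q(2s)\setminus Q(s)$.
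\end{lem}
\begin{proof}
For (a), let $\tau=\epsilon s^2$, with $\epsilon$ a small constant. Paths of duration at least $\tau$ are counted by \eqref{eq:count}, applied to $\{h\ge\tau\}$. Each other path traverses one of boundedly many rectangles, each of which is traversed with probability at most $1/2$. Apply Reimer's inequality.

For (b), we may assume that $K=s/\ell(H)$ is large. Put $\tau=\lceil K\ell(H)^2\rceil$. Except with probability $Ce^{-cK}$, no path in $Q(3s)$ moves horizontally by $s/100$ within $3\tau$ steps. Each crossing then lasts at least $3\tau$ steps. So it contains a site of height at least $\tau$, on a row divisible by $\tau$, followed by $\tau$ further steps. On average $Q(2s)$ contains $O(K^{3/2})$ sites of that height on those rows. Each fails to receive a tributary as in Lemma~\ref{lem:basic}(c) within $\tau$ steps with probability at most $Ce^{-cK}$. The trees $T_u$ so obtained, their possible children, and their paths to the crossing all lie in the annulus. Their existence is the required event.
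\end{proof}

The next two statements show that two networks cannot drift far apart under pruning.

\begin{lem}\label{lem:coarse}
There is $\epsilon_0>0$ with the following property. Let $A,B$ be monotone networks with $\ell(B_i)\le\epsilon_0\ell(A_i)$ for at least $m/10$ indices $i\le m$. Then the sources of $A_m$ outside $B_m$ have density at most $C2^{-m}N(A_m)$. In particular, $N(A_m)\le2N(B_m)$ if $m$ is large.
\end{lem}
\begin{proof}
We may assume $m$ large. Let $u_m$ be a source of $A_m$ outside $B_m$. Both its children are in $A_{m-1}$, and one of them is outside $B_{m-1}$. The tree of that child contains a source $u_{m-1}$ of $A_{m-1}$ outside $B_{m-1}$. Call the other child $w_m$. Continue down to a source $u_0$ of $A$. The sites $w_i\in A_{i-1}$ are unrelated, and distinct $u_m$ give distinct $u_0$.

Suppose that $u_0\in Q(\ell(A))$, and put $s_i=\sqrt{\epsilon_0}\,\ell(A_i)$. Choose at least $m/50$ of the given indices, at least three apart, with $s_i\ge\ell(A)$. For each of them, either the event of Lemma~\ref{lem:annulus}(b) for $B_i$ fails at scale $s_i$, or $T_{u_i}\subset Q(2s_i)$. The failures are independent. In the second case a witness for $A_{i-1}$ is rooted at $w_i\in Q(2s_i)$, and these witnesses are disjoint. So such a $u_0$ exists with probability at most $2^{m+1}(C\sqrt{\epsilon_0})^{m/100}$.

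By Lemma~\ref{lem:planar} and Cauchy--Schwarz, the density in question is at most $CN(A)$ times the square root of this bound. Since $N(A)\le C^mN(A_m)$, a small $\epsilon_0$ suffices.
\end{proof}

\begin{cor}\label{cor:comparable}
If $A,B$ are monotone, $m$ is large and $\frac12\le N(A_m)/N(B_m)\le2$, then $\ell(A_n)\asymp\ell(B_n)$ for $m/2\le n\le2m$.
\end{cor}
\begin{proof}
The conclusion of Lemma~\ref{lem:coarse} fails for $(A,B_3)$. So $\ell(A_i)\le C\ell(B_i)$ for all but $m/10$ indices $i\le m$. For these indices, $\ell(A_i)\le\epsilon_0\ell(B_{i+r})$ with a constant $r$. The lemma applied to $(B_r,A)$ gives $N(B_{n+r})\le2N(A_n)$. Now exchange $A$ and $B$.
\end{proof}

\begin{lem}\label{lem:shallow}
Let $A=H_3$, with $H$ monotone, and let $\ell=\ell(A)$. A box of size $K\ell$ contains the root of a witness for $A$ of height at most $\epsilon\ell^2$ with probability at most $C_K\epsilon^{3/4}$.
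\end{lem}
\begin{proof}
Cover the box by $O(\epsilon^{-5/4})$ rectangles of width $\epsilon^{1/4}\ell$ and duration $\epsilon\ell^2$. Such a witness rooted in one of them either moves horizontally by $\epsilon^{1/4}\ell$, or places eight disjoint witnesses for $H$ in a box of size $3\epsilon^{1/4}\ell$. By the barrier bound and Reimer's inequality, this has probability $O(\epsilon^2)$.
\end{proof}

\section{Resampling a basin}\label{sec:resample}

Conditioning a basin to equal $\Gamma$ fixes some arrows along its boundary and leaves all other variables independent. Write $\P_\Gamma$ for the resulting law. Given the basins of several unrelated sites and all variables outside them, their trees are independent with laws of this form. We show that such a tree can be given a prescribed order at bounded cost.

We use the following consequence of Donsker's theorem. Finitely many independent walks follow prescribed tubes around polygonal lines, rescaled diffusively to a large scale, with probability bounded below. Two paths whose tubes exchange sides are forced to merge.

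Call $\Gamma$ \emph{$s$-fat} if it contains both possible parents of every site of some box of size $s$. Under $\P_\Gamma$, the variables in this box are unconditioned. With probability at least $c$, two paths pass on either side of $Q(2s)$ and merge by time $Cs^2$. So \eqref{eq:bias} shows that the sites with $s$-fat basin form a network of scale at most $Cs$.

\begin{lem}\label{lem:resample}
For every $K$ there are $n$ and $c>0$ such that the following holds. Let $A=H_n$, with $H$ monotone, and let $\ell=\ell(A)$. Let $\Gamma$ be a basin of $o$ of diameter at most $K\ell$.
\begin{enumerate}
\item[(a)] If $\Gamma$ is $\ell/K$-fat, then $\P_\Gamma(o\in A\setminus\Phi A)\ge c\,\P_\Gamma(o\notin A)$.
\item[(b)] $\P_\Gamma(o\notin\Phi A)\ge c\,\P_\Gamma(\Gamma\text{ contains no witness for $A$ of height at most }\ell^2/K)$. This remains true if further variables are fixed within a strip of at most $\ell^2/(10K)$ consecutive rows.
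\end{enumerate}
\end{lem}
\begin{proof}
(a) Reimer's inequality gives $\P_\Gamma(o\in\Phi A)\le\P_\Gamma(o\in A)^2$, so it is enough to show $\P_\Gamma(o\in A)\ge c$. Write $A=\Phi^{3r}A'$ and $s=C\ell(A')$. By \eqref{eq:W}, Lemma~\ref{lem:planar} and the barrier bound, a box of size $s$ contains a witness for $A'$ rooted on its last row with probability at least $1/2$. By Lemma~\ref{lem:prune}, we can choose $r=r(K)$ with $100\cdot2^rs\le\ell/K$.

Inside the unconditioned box, place $2^r$ columns of $4^r$ boxes of size $s$, separated by gaps as large as the boxes. Require each box to contain such a witness. Lead the path from each root into the gap on the right of its column, and then along a lane of its own, giving earlier boxes lanes further to the right. After the last boxes, merge neighbouring paths in pairs, $3r$ times over. For large $n$ this has probability at least $c$, and it produces a witness for $A$.

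(b) Start a path $\pi$ on the earliest row of $\Gamma$. Its steps may be generated by independent signs, a sign being reversed when it would lead out of $\Gamma$. Cut time into blocks of $\tau=\lfloor\ell^2/(10K)\rfloor$ steps. Require the sums of the signs in successive blocks to be alternately less than $-K\ell$ and greater than $K\ell$, ignoring the at most two blocks that meet the strip. This has probability at least $c$.

It forces $\pi$ to occupy the leftmost site of some row, and the rightmost site of some row, in any $7\tau$ consecutive steps. So all tributaries of $\pi$ have height at most $\ell^2/K$. If $o\in\Phi A$, one of their trees contains a witness for $A$. Given $\pi$, the variables off $\pi$ keep their law, and the claim follows.
\end{proof}

\section{A spinal description of discrepancies}\label{sec:spine}

In this section and the next, $F$ and $G$ are monotone networks such that
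\begin{equation}\label{eq:standing}
K_0^{-1}\le\ell(F_j)/\ell(G_j)\le K_0\qquad\text{for }m/2\le j\le2m.
\end{equation}
Constants may depend on $K_0$, and $m$ is large in terms of all constants. The levels of the tokens defined below stay within bounded distance of $[2m/3,3m/2]$. For all $i$, put $\ell_i=\min(\ell(F_i),\ell(G_i))$ and $Q_i=Q(\ell_i)$. Witnesses may be for either network.

We \emph{read} the order of a tributary in $F$ if it arrives from the left, and in $G$ if it arrives from the right. An absent tributary has order $-1$. A \emph{token} moves along a path and carries a \emph{level} $b$. When it meets a tributary of order $y$,
\[
\text{it keeps level $b$ if $y\le b-2$,}\qquad\text{it moves to level $b+1$ if $y=b$,}\qquad\text{and otherwise it dies.}
\]
The outside of a basin is independent of its inside, so the token's basin and level form a killed Markov chain. Let $\mathsf K_{j,k}$ be the sub-Markov kernel that takes a starting basin at level $j$ to the basin on first reaching level $k$. It also acts on shapes.

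Define a signed measure on shapes by
\[
D_b(\Gamma)=\P(\Gamma_o=\Gamma,\ o\in F_b)-\P(\Gamma_o=\Gamma,\ o\in G_b).
\]
Start a token of level $b$ according to $D_b$, and let $\sigma_{b+1}$ be the resulting signed measure after one step, on the event that this step raises the level. We write $\|\cdot\|$ for total variation norm.

\begin{lem}\label{lem:linear}
\begin{enumerate}
\item[(a)] $\sigma_k=\sigma_j\mathsf K_{j,k}$ for $j\le k$. In particular, $\|\sigma_j^+\|$ and $\|\sigma_j^-\|$ are nonincreasing in $j$.
\item[(b)] $-\|\sigma_b^-\|\le N(F_b)-N(G_b)\le\|\sigma_b^+\|$, and $\|D_b^\pm\|\le C\ell_b^2\|\sigma_b^\pm\|$.
\item[(c)] $\|\sigma_{b+1}^-\|$ is at most twice the density of the sources of $G_b$ outside $F_b$.
\end{enumerate}
\end{lem}
\begin{proof}
Given the shapes of the left and right children of $o$, let $\alpha_b$ and $\beta_b$ be the probabilities that they lie in $F_b$. The two subtrees are independent, so $o\in F_b$ has conditional probability
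\[
\alpha_b(1-\beta_{b-1})+\alpha_{b-1}(\beta_{b-1}-\beta_b)+\beta_b .
\]
This expression is symmetric in $\alpha,\beta$ and affine in each. Replace $F$ by $G$, first in the right child and then in the left. We get $D_b=D_b\mathsf R+\sigma_b$, where $\mathsf R$ is the kernel of a step that keeps level $b$. Shapes grow at each step, so $D_b=\sigma_b\sum_{n\ge0}\mathsf R^n$. This proves (a).

The same replacement, applied to the density of confluences, shows that $N(F_b)-N(G_b)$ is the $\sigma_b$-integral of the probability that the stay at level $b$ ends with a tributary of order at least $b$. The stay ends no later than the first tributary in $F_b\cap G_b$, so it has mean at most $C\ell_b^2$ by Lemma~\ref{lem:basic}(c). This proves (b).

Finally, $\|\sigma_{b+1}^-\|$ is at most the density of sites of $G_b\setminus F_b$ with a sibling in $F_b\cup G_b$. A component of $G_b\setminus F_b$ with $n$ sources contains at most $2n$ such sites.
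\end{proof}

An unusual boundary can create high orders in the basins next to it, so we need a weight that measures this effect. A \emph{state} $\x$ consists of a level $j$, a site $v$, and values for finitely many variables that determine the basin of $v$. It is \emph{pure} if it fixes only this basin. It is \emph{inside} $Q_i$ if $Q_i$ contains $T_v$ and all fixed variables. Under $\P^\x$ the other variables are unconditioned, and a token starts from $v$ with level $j$. Let $q_k(\x)$ be the probability that it reaches level $k$, with $q_k(\x)=1$ if $k\le j$.

Suppose that $\x$ is inside $Q_i$. Let $O_i$ be the largest order of a witness in $Q(2\ell_i)$ that is disjoint from $T_v$. Let $d_i$ be the least $d\ge0$ such that there are fewer than $2^d$ disjoint crossings at scale $\ell_i$. Put
\[
\kappa_i=\max(i,O_i)+d_i .
\]
Consider a witness of order $y>\kappa_i$ that is disjoint from $T_v$. It contains $2^{d_i}$ disjoint witnesses of order $y-d_i>O_i$, and one of them contains no crossing. Thus
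\begin{equation}\label{eq:avoid}
\text{such a witness contains a witness of order $y-d_i$ that avoids $Q_i$.}
\end{equation}
For a large constant $\Lambda$, to be fixed in Section~\ref{sec:memory}, the \emph{weight} of $\x$ is
\[
V(\x)=\min\big\{\E^\x\Lambda^{\kappa_i-j}:\ i\ge j,\ \x\text{ is inside }Q_i\big\}\ge1 .
\]
Let $i$ attain this minimum, and suppose that the token reaches level $j'>j$. Let $i'\ge\max(i+3,j')$ be the least index such that $Q_{i'}$ contains the token's tree at that moment and all its possible children. The \emph{revealed state} at level $j'$ fixes all variables in $Q_{i'}$.

\begin{lem}\label{lem:weight}
\textup{(a)} Let $\x$ have level $j$. Let $\x'$ be the revealed state at level $j+r$ or, if $\x$ is pure, the pure state on reaching that level. For every event $\cE$ determined by $\x'$ on which this level is reached,
\[
\E^\x[V(\x');\cE]\le C_\Lambda\big(\Lambda^{-r}V(\x)+\P^\x(\cE)^{1/2}\big).
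\]
\textup{(b)} Viewing shapes as pure states of level $j$, we have $\int V\,d|\sigma_j|\le C_\Lambda\ell_j^{-3}$.
\end{lem}
\begin{proof}
(a) Put $j'=j+r$ and $n_0=\max(i+3,j')$. Given the token's history, the variables outside its new basin have law $\P^{\x'}$. So the left side is at most $\sum_{n\ge n_0}\E^\x[\Lambda^{\kappa_n-j'};\cE,i'=n]$. Let $O_n^*$ be the largest order of a witness in $Q(2\ell_n)$ that avoids $Q_i$. By \eqref{eq:avoid},
\[
\Lambda^{\kappa_n}\le\Lambda^{\kappa_i+d_n}+\Lambda^{\max(n,O_n^*)+d_i+d_n}.
\]
The variables $d_i$, $d_n$ and $(O_n^*-n)^+$ do not involve $Q_i$. They have bounded exponential moments of all orders, by \eqref{eq:count} and Lemma~\ref{lem:annulus}(a).

No tributary met so far lies in $F_{j'}\cap G_{j'}$. So if $i'=n\ge n_0+5$, the event of Lemma~\ref{lem:annulus}(b) for this network fails at scale $\ell_{n-5}$. This failure has probability doubly exponentially small in $n-n_0$. The pair formed by the failure and $d_n$ is independent of $\kappa_i$. The first term above therefore contributes at most $C_\Lambda\Lambda^{-r}V(\x)$. By H\"older's inequality, the second contributes at most $C_\Lambda\Lambda^{n_0-j'}\P^\x(\cE)^{1/2}$. Since $\Lambda^{i-j}\le V(\x)$, (a) follows.

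(b) Let $Y$ be the set of confluences of $F_{j-1}\cup G_{j-1}$ with no child in $F_j\cap G_j$. We have $|D_{j-1}|(\Gamma)\le\P(\Gamma_o=\Gamma,\,o\in F_{j-1}\triangle G_{j-1})$, and so $|\sigma_j|(\Gamma)\le2\P(\Gamma_o=\Gamma,\,o\in Y)$.

Let $n\ge j$ be least such that $u+Q_n$ contains $T_u$ and its possible children for every $u\in Y\cap Q_j$. By Lemma~\ref{lem:annulus}(b), $n-j$ has a doubly exponential tail. By \eqref{eq:count} and Lemma~\ref{lem:annulus}(a), the maximum over $u\in Q_j$ and $j\le i\le n$ of $\kappa_i-j$, recentred at $u$, then has bounded exponential moments of all orders. Also $\E|Y\cap Q_j|^2\le C$. Average over $u\in Q_j$ and apply Cauchy--Schwarz.
\end{proof}

Put $t_i=\lceil4\ell_i^2\rceil$. Call a state of level $j$ \emph{$a$-live} if it is inside some $Q_i$ with $|i-j|\le a$ and, with probability at least $1/a$, the following hold: $\kappa_i\le j+a$; the token is alive on row $t_i$ with level at most $j+a$; and its tree at that time lies in $Q_{j+a}$. This notion does not involve $\Lambda$.

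\begin{lem}\label{lem:live}
\textup{(a)} Let $\x$ have level $j\le i$ and be inside $Q_i$. The probability that $\kappa_i\le i+y$ and the token reaches level $i+5y$ by row $\ell_{i+y}^2$ is at most $Ce^{-cy^2}$.

\textup{(b)} For every large $r$ there is $a$ such that each state of level $j$ with
\begin{equation}\label{eq:criterion}
V(\x)\le\Lambda^{r/50}\qquad\text{and}\qquad q_{j+r}(\x)\ge\Lambda^{-r/50}
\end{equation}
is $a$-live.
\end{lem}
\begin{proof}
By the barrier bound, we may assume in (a) that the token stays in $Q(\ell_{i+2y}/2)$. It meets tributaries of orders $i+4y,\dots,i+5y-1$, and $d_i\le y$. By \eqref{eq:avoid}, their trees contain $y$ disjoint witnesses of order $i+3y$ that avoid $Q_i$. Prolong each until its root is in $Q_{i+2y}$. Reimer's inequality bounds the probability by $(C2^{-y/3})^y$.

For (b), the index attaining $V(\x)$ satisfies $i\le j+r/50$. Take $y=\lfloor r/6\rfloor$. Markov's inequality gives $\P^\x(\kappa_i>i+y)\le\Lambda^{r/50-y}$. So, by (a), with probability at least $\Lambda^{-r/50}/2$ we have $\kappa_i\le j+r$ and the token reaches level $j+r$ after row $t_i$. Lemma~\ref{lem:annulus}(b) bounds the size of its tree, as in the previous proof.
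\end{proof}

\section{Loss of memory along the spine}\label{sec:memory}

Let $g_{j,k}$ be the value of $q_k$ at the \emph{leaf state} of level $j$, which is the pure state with basin $\{o\}$. The goal of this section is the following proposition.

\begin{prop}\label{prop:mix}
For a suitable $\Lambda$, there is $\gamma_0>0$ such that the following hold for $j\le i\le k$.
\begin{enumerate}
\item[(a)] Every $a$-live state $\x$ of level $j$ satisfies $q_k(\x)\ge c(a)g_{j,k}$.
\item[(b)] $g_{j,k}\asymp g_{j,i}\,g_{i,k}$ and $g_{j,k}\ge c^{\,k-j}$.
\item[(c)] $\min(\|\sigma_k^+\|,\|\sigma_k^-\|)\le Ce^{-\gamma_0(k-j)}g_{j,k}\,\ell_j^{-3}$.
\end{enumerate}
\end{prop}

The proof uses two lemmas. The first says that a live token can reach any typical basin. The second says that no state does much better than a typical basin.

Call a shape $\Gamma$ \emph{$(a,K)$-good at level $b$} if it has diameter at most $K\ell_b$, it is $\ell_b/K$-fat, and with $\P_\Gamma$-probability at least $1-1/(8a)$ it contains
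\begin{itemize}
\item no witness of order $b-2a-2$ and height at most $\ell_b^2/K$, and
\item at most $K^2$ disjoint paths of duration at least $\ell_b^2/(3K)$.
\end{itemize}
For fixed $a$ and $K_1$, we claim that, as $K\to\infty$,
\begin{equation}\label{eq:good}
\ell_b\,\nu\big(\text{height}\ge\ell_b^2/K_1,\ \text{diameter}\le K_1\ell_b,\ \text{not $(a,K)$-good at level }b\big)\longrightarrow0 .
\end{equation}
For fatness this is Lemma~\ref{lem:basic}(b). The other two requirements hold throughout $Q(2K_1\ell_b)$ with probability tending to one. The first follows from Lemma~\ref{lem:shallow}, and for the second the mean number of such paths is $O(K^{3/2})$ by \eqref{eq:W}. Now average over the roots in one row of $Q_b$, using Lemma~\ref{lem:planar} and Cauchy--Schwarz, and apply Markov's inequality.

\begin{lem}\label{lem:lower}
Given $a$ and $K$, for every large $r$ there is $c>0$ with the following property. Let $\x$ be $a$-live of level $j$, and let $\Gamma$ be $(a,K)$-good at level $b=j+r$. Suppose that $u+\Gamma$ contains both possible parents of every site of $Q=Q(\ell_b/2K)$. Then
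\[
\P^\x(\Gamma_u=\Gamma,\text{ and the token visits $u$ with level }b)\ge c\,\nu(\Gamma).
\]
\end{lem}
\begin{proof}
The event $\Gamma_u=\Gamma$ involves no variable in $Q$. So it has probability $\nu(\Gamma)$, and conditioning on it does not change the law inside $Q$. We work under this conditioning.

Let $i$ be as in the definition of liveness. Call a tributary of the token's path \emph{early} if it joins in the first $\epsilon\ell_i^2$ steps after row $t_i$, and \emph{late} if it joins after that, up to $u$. Conditioning on the path fixes only its own arrows. So Lemma~\ref{lem:basic}(a) shows that, for small $\epsilon=\epsilon(a)$, with probability close to one all early tributaries have height at most $\ell_i^2$ and order at most $j-2$. In particular their trees avoid $Q_i$. For large $r$, the barrier bound keeps these trees in $Q$. By Lemma~\ref{lem:basic}(c), for small $\epsilon'=\epsilon'(a,r)$, with probability close to one at least $r$ of them are $\epsilon'\ell_i$-fat. We make the total failure probability at most $1/(8a)$.

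If $\kappa_i\le j+a$, then $d_i\le2a$. By \eqref{eq:avoid}, a witness of order $b-2$ in the tree of a late tributary then contains one of order $b-2a-2$ that avoids $Q_i$. Likewise, a path of duration $\ell_b^2/K$ contains one of duration $\ell_b^2/(3K)$ that avoids $Q_i$. Since $\x$ is live and $\Gamma$ is good, with probability at least $1/(2a)$ all of the following hold.
\begin{itemize}
\item The token is alive on row $t_i$, with some level $b'\le j+a$.
\item The early tributaries are as above.
\item No late tributary has a witness of order $b-2$ and height at most $\ell_b^2/K$ in its tree.
\item At most $K^2$ late tributaries have height greater than $\ell_b^2/K$.
\end{itemize}

Condition on the path, on its tree at row $t_i$, and on the basins of the early and late tributaries. What remains of this event is one condition on each of a family of independent trees. For the first $b-b'$ fat early tributaries, replace the condition by the requirement that their orders are $b',b'+1,\dots,b-1$. For each late tributary, replace it by the requirement that its order is at most $b-2$; this is already implied when its height is at most $\ell_b^2/K$. By Lemma~\ref{lem:resample}, we lose at most a factor $c^{r+K^2}$. The token now climbs to level $b$ and stays there until $u$.
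\end{proof}

Write $(u+\Gamma,b)$ for the pure state of level $b$ with basin $u+\Gamma$. Each good $\Gamma$ admits at least $c\ell_b^3$ sites $u$ as in the lemma, and all these sites lie in $O(\ell_b^2)$ rows. The token visits one site per row. Summing over the admissible pairs and using the Markov property at $u$, we obtain
\begin{equation}\label{eq:minor}
q_k(\x)\ge c\,\ell_b\sum_{\Gamma\text{ good}}\nu(\Gamma)\,q_k(\Gamma,b),
\end{equation}
and, for pure $\x$,
\begin{equation}\label{eq:minor2}
\mathsf K_{j,b+1}(\x,\cdot)\ge c\,\ell_b^{-2}\sum_{(u,\Gamma)}\nu(\Gamma)\,\mathsf K_{b,b+1}(u+\Gamma,\cdot).
\end{equation}

We next check that live states are plentiful. Take $i=b-a_0$ and $t=\lfloor\epsilon\ell_i^2\rfloor$, for a small constant $\epsilon$ and a large constant $a_0$. By \eqref{eq:bias}, \eqref{eq:count}, Lemma~\ref{lem:annulus}(a) and the barrier bound, the following hold with probability at least $0.9$: the tree of $p^t(o)$ lies in $Q(\ell_i/2)$; $\kappa_i\le b$, even when all witnesses are counted; and $p^{t_i}(o)$ has order at most $b-2$ in both networks, with its tree in $Q_b$. Hence the leaf state is $a_0$-live. So is the basin of $p^t(o)$, with probability at least $0.8$.

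By \eqref{eq:bias} and \eqref{eq:good}, for large $K$ the good shapes with an $a_0$-live translate therefore have $\nu$-measure at least $c/\ell_b$. Fix $k$, and let $I_j$ be the infimum of $q_k$ over $a_0$-live states of level $j$. Then \eqref{eq:minor} gives
\begin{equation}\label{eq:liveI}
q_k(\x)\ge c(a,r)\,I_{j+r}\qquad\text{for $a$-live $\x$ of level $j$ and }r\ge r_0(a).
\end{equation}
Iterating with $a=a_0$, we find a constant $C_1\ge2$, independent of $\Lambda$, such that
\begin{equation}\label{eq:growth}
I_{j+r}\le C_1^rI_j\qquad\text{for }r\ge r_0(a_0).
\end{equation}
Enlarge $C_1$ so that $N(H)\le C_1N(\Phi H)$ for all networks $H$, and fix $\Lambda=C_1^{200}$.

\begin{lem}\label{lem:upper}
Every state $\x$ of level $j\le k$ satisfies $q_k(\x)\le C\,V(\x)I_j$.
\end{lem}
\begin{proof}
\emph{Reduction.} Let $M_j\le1$ be the supremum of $q_k/V$ over states of level $j$. If $\cE$ is determined by the revealed state at level $j+r\le k$, Lemma~\ref{lem:weight}(a) gives
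\begin{equation}\label{eq:restart}
\P^\x(\cE,\text{ and the token reaches level }k)\le C_\Lambda M_{j+r}\big(\Lambda^{-r}V(\x)+\P^\x(\cE)^{1/2}\big).
\end{equation}
This applies to any event determined by the variables in $Q_{j+r}$. Fix $r_1\ge r_0(a_0)$ with $2C_\Lambda(C_1/\Lambda)^{r_1}\le1/10$. Call such an event \emph{negligible} if $r_1\le r\le C$ and $\P^\x(\cE)\le\Lambda^{-2r}V(\x)^2$.

We will show that, outside five negligible events, the token reaches level $k$ with probability at most $CI_{j-r_2}$, where $r_2$ is a large constant. For $k-j$ larger than a constant, this gives
\[
M_j\le CI_{j-r_2}+\tfrac12\max_{r_1\le r\le C}C_1^{-r}M_{j+r}.
\]
For bounded $k-j$, \eqref{eq:growth} gives $I_{j-r_2}\ge c$. Downward induction and \eqref{eq:growth} then yield $M_j\le CI_{j-r_2}$ for all $j$. Finally \eqref{eq:restart} gives $M_j\le CM_{j+r_2}\le CI_j$.

If $V(\x)\ge\Lambda^{r_1}$, the whole probability space is negligible. So we assume that $\x$ is inside $Q_i$, with $j\le i\le j+r_1$ and $\E^\x\Lambda^{\kappa_i-j}\le\Lambda^{r_1}$. Let $v$ be its starting site.

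\emph{The corridor.} Put $s=\ell_{j+r_1}$ and $t=\lceil s^2\rceil+1$. Let $J$ be the set of sites $(x,2t)$ with $|x|\le Ks$. The \emph{corridor} consists of the sites in rows $-2t,\dots,2t$ that drain into $J$. Its two \emph{walls}, read backwards in time, are simple random walks. The \emph{outlets} are the sites of $J$ of height at least $t$. The \emph{fibre} of an outlet is the part of its tree in row $t$. The \emph{inputs} are the sites of the corridor in row $-t$ of height at least $t$. We discard the following events, choosing the parameters in the order listed.
\begin{enumerate}
\item A wall moves by more than $Ks/2$. This is determined in $Q(2Ks)$ and has probability at most $Ce^{-cK^2}$, so it is negligible for large $K$.
\item Event (1) fails, but one of the following occurs.
\begin{itemize}
\item Two inputs, or an input and a wall, are within distance $\eta s$, or a fibre is shorter than $\eta s$.
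\item A wall moves by $\eta s/10$ within $\eta't$ rows of row $-t$ or row $t$.
\item $\kappa_i>j+B$, or the corridor contains a witness of order greater than $j+B$ that is disjoint from $T_v$.
\item Some outlet has no site of $F_{j-B}\cap G_{j-B}$ upstream whose tree lies after row $t$.
\end{itemize}
This is determined in $Q(2Ks)$. Its probability tends to $0$ as $\eta\to0$, then $\eta'\to0$, and $B\to\infty$. For the first item, use Reimer's inequality and \eqref{eq:W}. For the third, use \eqref{eq:avoid} and \eqref{eq:count}. For the fourth, use Lemma~\ref{lem:basic}(b).
\item $\kappa_i\le j+B$, and the token reaches level $j+r_3$ by row $2t$. This is negligible for large $r_3$, by Lemma~\ref{lem:live}(a).
\item The token's tree on reaching level $j+r_3$ has diameter greater than $K's$. This is negligible for large $K'$, by Lemma~\ref{lem:annulus}(b).
\end{enumerate}
Outside these events, the numbers of inputs and of outlets are at most a constant $n\ge1$. A token that reaches level $k$ passes through an outlet $u$, with a level $b\in[j,j+r_3]$.

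\emph{Rerouting.} Let $\omega$ have law $\P^\x$. Obtain $\omega'$ by resampling all variables of the corridor strictly between rows $-t$ and $t$, including those fixed by $\x$, from their law under $\P$ given the corridor. Outside event (1) the walls avoid $Q_i$, so there $\omega'$ has law $\P$. The inputs, their trees, the outlets and the fibres are unchanged.

In $\omega$, the paths from the inputs to the outlets form a plane forest. Given $\omega$, with probability at least a constant $c_1$ they form the same combinatorial forest in $\omega'$. To see this, use tubes that bring the inputs into the strip $|x|\le Ks/4$ during the first $\eta't$ steps, perform the required mergers there, and lead the resulting paths to the middles of their fibres during the last $\eta't$ steps before row $t$.

Remove from the trees of the outlets the trees of the inputs and the paths from the inputs. Call the remaining subtrees \emph{pieces}. Put $\beta=j-B-n-1$. Call $\omega'$ \emph{regular} if the following hold.
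\begin{itemize}
\item The tree of each outlet contains an $s/K''$-fat piece.
\item At most $(K'')^2$ pieces have height greater than $s^2/K''$.
\item Given the basins of the pieces, with $\P$-probability at least $1/2$ no piece contains a witness of order $\beta$ and height at most $s^2/K''$.
\item Each outlet whose basin has diameter at most $(4K+2K')s$ has a shape that is $(a_0,K'')$-good at all levels in $[j,j+r_3]$.
\end{itemize}
By \eqref{eq:good} and the estimates used to prove it, the probability that $\omega'$ is irregular tends to $0$ as $K''\to\infty$. Regularity is determined in a box whose size does not depend on $K''$. Our fifth event is that, given $\omega$, the probability of irregularity exceeds $c_1/2$. By Markov's inequality, it is negligible for large $K''$.

\emph{Restoring the orders.} Consider an outlet other than $u$. Read all orders in its tree in $F$ if it is to the left of $u$, and in $G$ otherwise. Let $y_0$ be the order obtained by applying the Horton--Strahler recursion to its inputs alone, with $y_0=-1$ if it has none. If its pieces have order at most $z\ge0$, induction over the mergers of the inputs shows that
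\begin{equation}\label{eq:inputs}
y_0\le\text{order of the outlet}\le\max(y_0,z+n).
\end{equation}
So its order $y$ in $\omega$ satisfies $y\ge j-B$, and either $y=y_0$ or $y_0<y\le j+B+n$.

Obtain $\omega''$ from $\omega'$ by resampling the pieces given their basins. The pieces are the maximal subtrees rooted in rows $\ge-t$ that do not reach row $-2t$. They are thus selected by their basins alone, and this step preserves $\P$.

For each outlet other than $u$, require all its pieces to have order at most $\beta$, except that one fat piece should have order exactly $y$ if $y>y_0$. If $\omega'$ is regular, Lemma~\ref{lem:resample} shows that this has probability at least $c$. Suppose also that the forest is unchanged. Since $\beta+n<y$, \eqref{eq:inputs} shows that the outlet again has order $y$.

All other sites of row $2t$, apart from $u$, have the same trees as in $\omega$, and the later variables are unchanged. So a token started from $u$ with level $b$ has the same future in $\omega''$ as in $\omega$. Moreover $\Gamma_u$ is good in $\omega''$, by (4) and regularity. Therefore, outside the five events, the token reaches level $k$ with probability at most
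\[
Cs\sum_{b=j}^{j+r_3}\ \sum_{\Gamma\text{ good at level }b}\nu(\Gamma)\,q_k(\Gamma,b).
\]
By \eqref{eq:minor}, this is at most $CI_{j-r_2}$ for a large constant $r_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mix}]
The leaf state is $a_0$-live and has bounded weight, so $g_{j,k}\asymp I_j$ by Lemma~\ref{lem:upper}. Applying \eqref{eq:restart} to this state gives $I_j\le CI_{j+r}$. With \eqref{eq:growth}, it follows that $I_j\asymp I_{j+1}$. This proves the lower bound in (b), and (a) follows from \eqref{eq:liveI}.

Condition the chain of pure states on reaching level $k$, and mark the conditioned law by a tilde. For $\x$ of level $j$ with $q_k(\x)>0$, put $\widetilde V(\x)=V(\x)I_j/q_k(\x)$. Lemma~\ref{lem:upper} says that $\widetilde V\ge c$. If $\x'$ is the state at level $j+r\le k$ and $r$ is large, Lemma~\ref{lem:weight}(a) and \eqref{eq:growth} give
\[
\widetilde\E^\x\widetilde V(\x')\le C_\Lambda C_1^r\big(\Lambda^{-r}V(\x)+q_{j+r}(\x)^{1/2}\big)\frac{I_j}{q_k(\x)} .
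\]
If \eqref{eq:criterion} fails, then $q_{j+r}(\x)^{1/2}\le\Lambda^{-r/100}V(\x)$, and the right side is at most $2C_\Lambda C_1^{-r}\widetilde V(\x)$. If \eqref{eq:criterion} holds, then $\x$ is live, and by (a) the right side is at most a constant $C(r)$. We draw two conclusions.
\begin{itemize}
\item For a fixed large $r$, we have $\widetilde\E^\x\widetilde V(\x')\le\frac12\widetilde V(\x)+C$.
\item Since $\widetilde V\ge c$, a state with $\widetilde V\le K$ must satisfy \eqref{eq:criterion} for some $r=r(K)$, provided its level is at most $k-r$. It is therefore live, with bounded weight.
\end{itemize}
For states of the second kind, \eqref{eq:minor2} bounds the transition kernel below by a common measure. The integral of $q_k$ against this measure is at least $cI_b\ge c'q_k(\x)$. So the conditioned kernel is also bounded below by a common measure, of mass at least $c(K)$.

We now use Harris' theorem in the form of \cite[Theorem 1.3]{HM}. Suppose that a Markov kernel $P$ satisfies $P\widetilde V\le\frac12\widetilde V+C$ and is bounded below on $\{\widetilde V\le K\}$, where $K>4C$, by a common measure of mass $c$. Then $P$ strictly contracts the distance $\int(1+\delta\widetilde V)\,d|\mu_1-\mu_2|$ between probability measures. Here $\delta>0$ and the contraction factor depend only on $C,K,c$.

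We apply this to successive blocks of levels, whose length is a large multiple of $r$. Let $\pi$ be the conditioned law at level $k$ from the leaf state. We obtain
\[
\|\mathsf K_{j,k}(\x,\cdot)-q_k(\x)\pi\|\le Ce^{-\gamma_0(k-j)}V(\x)\,g_{j,k}.
\]
Integrate against $\sigma_j$ and use Lemma~\ref{lem:weight}(b). Then $\sigma_k$ is within $Ce^{-\gamma_0(k-j)}g_{j,k}\ell_j^{-3}$ of a measure of one sign. This proves (c).

For (b), condition instead on reaching level $i$, starting from the leaf state. The mean of $\widetilde V$ stays bounded. At level $i$ we have $\widetilde V=V$, so Lemma~\ref{lem:upper} gives $g_{j,k}\le Cg_{j,i}g_{i,k}$. At level $i-r$, for a large constant $r$, the conditioned chain is live with probability at least $1/2$. So (a) gives $g_{j,k}\ge cg_{j,i}g_{i-r,k}\ge c'g_{j,i}g_{i,k}$. If $i-j<r$, use $I_j\asymp I_i$ instead.
\end{proof}

\section{The comparison}\label{sec:comparison}

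For a network $A$ of scale $\ell$ and $u\ge0$, define
\[
\Theta_A(u)=\ell\,\P\big(o\in A,\ h(o)\ge u\ell^2\big).
\]
Theorem~\ref{thm:main} will be deduced from the following statement.

\begin{thm}\label{thm:attract}
There are constants $\lambda$ and $\gamma>0$ and a function $\Theta$ such that, for all monotone networks $H$ and all $k\ge0$,
\[
\Big|\frac{\ell(H_{k+1})}{\ell(H_k)}-\lambda\Big|+\sup_{u\ge0}|\Theta_{H_k}(u)-\Theta(u)|\le Ce^{-\gamma k}.
\]
\end{thm}

Two more lemmas are needed. The first expresses the scale invariance of $\Ber(\mu)$ for small $\mu$. The second will show that $g_{j,k}$ depends continuously on $\mu$.

\begin{lem}\label{lem:ber}
There are $c>0$, numbers $\beta_j\ge C^{-j-1}$ and functions $\vartheta_j$ such that, for small $\mu$ and $j\le c\log(1/\mu)$,
\[
\big|\mu^{-1}N(\Ber(\mu)_j)-\beta_j\big|+\sup_{u\ge0}\big|\mu^{-1/3}\P\big(o\in\Ber(\mu)_j,\ h(o)\ge u\mu^{-2/3}\big)-\vartheta_j(u)\big|\le\mu^c .
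\]
\end{lem}
\begin{proof}
Lemma~\ref{lem:basic}(a) gives $\ell(\Ber(\mu))\asymp\mu^{-1/3}$, so the bound on $\beta_j$ will follow from Lemma~\ref{lem:prune}. It suffices to compare $\mu$ with any $\mu'\le\mu$. Rescale each model diffusively so that its marks have the same intensity, of order one. Let $K=\mu^{-c_0}$ with $c_0$ small, and choose $c$ so that the rescaled scale at level $j+1$ is at most $K$. By \eqref{eq:W} and \eqref{eq:short}, we may assume $K^{-1}\le u\le K^2$.

Up to rounding and a constant factor, the two quantities are the mean number of sources of level $j$ in $[0,1]^2$, and the mean number of sites of $[0,1]\times\{0\}$ that have order at least $j$ and are reached from time $-u$. These counts have bounded second moments, by Lemma~\ref{lem:planar}. So it is enough to couple them except with polynomially small probability.

By Lemma~\ref{lem:annulus}(b), we may delete the marks outside $Q(K^2)$. By Lemma~\ref{lem:basic}(b), we may replace the row at time $-u$ by a Bernoulli sample of its sites in $Q(K^2)$, of intensity $K^2$. These changes affect the counts with probability $O(1/K)$. There remain $O(K^6)$ starting points. In both models they can be coupled with the same Poisson points.

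Attach independent walks to these points. A simple random walk can be coupled with a Brownian motion so that, over $n$ steps, they differ by more than $C\log n+x$ with probability at most $Ce^{-cx}$ \cite{KMT}. So we may assume that the walks of both models are within $\delta=\mu^{1/4}$ of the same independent Brownian motions. Construct coalescing paths by deleting the walk of larger index at each meeting. The counts are then determined by the chronological order of the starting times and pairwise first meeting times, and by the positions of the meetings and paths relative to $[0,1]^2$.

For a given pair, the discrete and Brownian first meeting times differ by more than $\delta$ with probability $O(\delta^{1/2})$. Indeed, once the Brownian difference is within $4\delta$ of zero, it passes $4\delta$ on the other side within time $\delta$, except with this probability. If a second meeting occurs within time $3\delta$ of another meeting time, of a starting time, or of time $0$ or $1$, then with high probability its two paths are within $\delta^{1/3}$ of each other at that time. This has polynomially small probability, since one of the two has an independent starting position with bounded density. Proximity to the sides of the square is excluded in the same way. A union bound over $O(K^{24})$ cases completes the proof when $c_0$ is small.
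\end{proof}

\begin{lem}\label{lem:near}
Let $A'\subset B'$ be monotone networks, and put $A=\Phi A'$ and $B=\Phi B'$. If $\rho(B\setminus A)\le\epsilon^4\rho(B)$, then the sources of $B$ outside $A$ have density at most $C\epsilon N(B)$.
\end{lem}
\begin{proof}
Assume $\epsilon\le1$, and put $\ell=\ell(B)$ and $\tau=\epsilon^3\ell^2$. The sources in question that receive no tributary in $B'$ within $\tau$ steps begin disjoint paths in $B\setminus A$. So they have density at most $\rho(B\setminus A)/\tau$.

Any other source is a confluence of $B'$. Either its path moves by $\epsilon\ell$ within $\tau$ steps, or a witness for $B'$, disjoint from its tree, is rooted within distance $2\epsilon\ell$. By Kolmogorov's inequality, Reimer's inequality and Lemma~\ref{lem:basic}(a), these have density at most $C\epsilon N(B')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:attract}]
Let $m$ be large and let $k\ge C_2m$, for a large constant $C_2$. Put
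\[
F=H_{k-m},\qquad\mu=N(F_m)/\beta_m,\qquad G^\theta=\Ber(\theta\mu),\qquad \mathsf N_j=N(F_j).
\]
Then $\mu\le C^m2^{-k}$. By Lemma~\ref{lem:ber}, for $j\le2m$ and $\theta$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{eq:scaling}
N(G_j^\theta)=\theta\mu\beta_j\big(1+O(e^{-m})\big),\qquad\rho(G_j^\theta)=(\theta\mu)^{1/3}\vartheta_j(0)\big(1+O(e^{-m})\big).
\end{equation}
Corollary~\ref{cor:comparable} applies to $F$ and $G^1$. So there is a small constant $\theta_0$ with $\ell(F_j)\le\epsilon_0\ell(G_j^\theta)$ for $\theta\in[\theta_0,2\theta_0]$ and $m/2\le j\le2m$. Also, \eqref{eq:standing} holds for $(F,G^\theta)$ with one constant $K_0$ for all $\theta\in[\theta_0,2]$. We mark the objects attached to this pair with a superscript $\theta$.

\emph{Continuity.} We claim that, for some constant $\epsilon>0$,
\begin{equation}\label{eq:continuity}
g_{i,j}^{\theta'}\le Ce^{\gamma_0(j-i)/2}g_{i,j}^\theta\qquad\text{whenever }|\theta-\theta'|\le2\epsilon .
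\end{equation}
Fix $n$. The two tokens started from the leaf state of level $i$ agree up to level $i+n$ unless they meet a tributary in $G_b^\theta\triangle G_b^{\theta'}$, for some $b\in[i-1,i+n]$. By Lemmas~\ref{lem:basic}(c) and~\ref{lem:annulus}(b), with probability close to one the tree of any such tributary lies in a box of size $K\ell_i$. It contains a source of the larger network outside the smaller one. By \eqref{eq:scaling} and Lemma~\ref{lem:near}, this is unlikely when $\epsilon$ is small.

Since $g_{i,i+n}\ge c^n$, we get $g_{i,i+n}^{\theta'}\le2g_{i,i+n}^\theta$ for small $\epsilon=\epsilon(n)$. Proposition~\ref{prop:mix}(b) then gives $g_{i,j}^{\theta'}\le C(n)C^{(j-i)/n}g_{i,j}^\theta$. Taking $n$ large proves \eqref{eq:continuity}. We may assume $\epsilon\le\theta_0/3$.

\emph{Sliding.} Say that $\theta$ is \emph{$\alpha$-below} if $\|(\sigma_j^\theta)^-\|\le e^{-\alpha m}\mathsf N_j$ for all $|j-m|\le\alpha m$. Define \emph{$\alpha$-above} in the same way with the positive part. By Lemmas~\ref{lem:coarse} and~\ref{lem:linear}(c), every $\theta\in[\theta_0,2\theta_0]$ is $\frac1{10}$-below.

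Suppose that $\theta-\epsilon$ and $\theta\le1$ are both $\alpha$-below. We show that each $\theta'\in[\theta,\theta+\epsilon]$ is $\alpha'$-below or $\alpha'$-above, for some $\alpha'=\alpha'(\alpha)>0$. Write $\sigma=\sigma^{\theta-\epsilon}$. By Lemma~\ref{lem:linear}(b), applied to both parameters, and by \eqref{eq:scaling},
\[
\|\sigma_j^+\|\ge N(G_j^\theta)-N(G_j^{\theta-\epsilon})-e^{-\alpha m}\mathsf N_j\ge c\epsilon\mathsf N_j\qquad\text{for }|j-m|\le\alpha m.
\]
Choose $\alpha_1\le\alpha$ with $C_1^{\alpha_1}\le e^\alpha$, and put $i=\lceil m-\alpha_1m\rceil$. For fixed $r$,
\[
\int q_{i+r}\,d\sigma_i^+\ge\|\sigma_{i+r}^+\|\ge c\epsilon C_1^{-r}\mathsf N_i .
\]
By Lemma~\ref{lem:weight}(b), the states violating \eqref{eq:criterion} contribute at most $CC_1^{-4r}\mathsf N_i$ to this integral. Taking $r$ large, we see that $\sigma_i^+$ gives mass at least $c\mathsf N_i$ to $a$-live states, for a constant $a$. So, for $i\le j\le m$, Proposition~\ref{prop:mix}(a) gives
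\[
c\,\mathsf N_i\,g_{i,j}^{\theta-\epsilon}\le\int q_j\,d\sigma_i^+\le\|\sigma_j\|+\|\sigma_i^-\|\le C\mathsf N_j .
\]
Combining this with \eqref{eq:continuity} and Proposition~\ref{prop:mix}(c),
\[
\min\big(\|(\sigma_j^{\theta'})^+\|,\|(\sigma_j^{\theta'})^-\|\big)\le Ce^{-\gamma_0(j-i)/2}\mathsf N_j .
\]
Take $j=\lfloor m-\alpha'm\rfloor$, with $\alpha'$ much smaller than $\gamma_0\alpha_1$. Both norms are nonincreasing in the level, and $\mathsf N$ falls by at most a factor $C_1$ per level. This proves the assertion.

By Lemma~\ref{lem:linear}(b) and \eqref{eq:scaling} at level $m$, a parameter $\theta'\le1-e^{-\alpha'm/2}$ cannot be $\alpha'$-above. Likewise, a parameter $\theta'\ge1+e^{-\alpha'm/2}$ cannot be $\alpha'$-below. Start in $[\theta_0,2\theta_0]$, advance in steps of $\epsilon$ to $1-\epsilon/2$, and apply the assertion once more. The number of steps is bounded. So there is a constant $\alpha>0$ such that, with $\delta=e^{-\alpha m/2}$, the parameter $1-\delta$ is $\alpha$-below and $1+\delta$ is $\alpha$-above.

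\emph{Conclusion.} Lemma~\ref{lem:linear}(b) now places $N(F_{m+1})$ and $\P(o\in F_m,h(o)\ge t)$ between the corresponding quantities for $G^{1-\delta}$ and $G^{1+\delta}$, up to errors $O(\delta\mathsf N_m)$ and $O(\delta\mathsf N_m^{1/3})$. Also $\rho(G_m^{1+\delta}\setminus G_m^{1-\delta})=O(\delta\mathsf N_m^{1/3})$ by \eqref{eq:scaling}. Since $F_m=H_k$, Lemma~\ref{lem:ber} gives
\[
\frac{\ell(H_{k+1})}{\ell(H_k)}=\Big(\frac{\beta_m}{\beta_{m+1}}\Big)^{1/3}+O(\delta),\qquad\Theta_{H_k}(u)=\beta_m^{-1/3}\vartheta_m(u\beta_m^{-2/3})+O(\delta).
\]
This holds for every $H$ and every $k\ge C_2m$. Comparing two values of $m$ through one large $k$, we see that the main terms converge exponentially fast, to limits $\lambda$ and $\Theta(u)$. Now take $m=\lfloor k/C_2\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The errors in Theorem~\ref{thm:attract} are summable, so
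\[
\ell(H_k)=c_H\lambda^k\big(1+O(e^{-\gamma k})\big).
\]
Lemma~\ref{lem:prune} gives $\lambda>2^{1/3}$. We have $\rho(H_k)=\Theta_{H_k}(0)/\ell(H_k)$, and $\Theta(0)>0$ by Lemma~\ref{lem:basic}(a). This proves (a), with $\xi=\Theta(0)(1-1/\lambda)$.

Put $\Psi(u)=\frac12\sqrt{\pi u}\,\Theta(u)$. With $u=t/\ell(H_k)^2$, \eqref{eq:W} and Theorem~\ref{thm:attract} give
\begin{equation}\label{eq:final}
\P(S^H(o)\ge k\mid h(o)\ge t)=\Psi(u)+O\big(\sqrt u\,e^{-\gamma k}+1/t\big).
\end{equation}
By Lemma~\ref{lem:basic}(a) and (b), the left side is at most $C\sqrt u$ and at least $1-C/\sqrt u$. Hence $\Psi$ obeys the same bounds.

Since $\Ber(\mu)$ increases with $\mu$, each function $\sqrt u\,\vartheta_m(u)$ is nondecreasing, and so is $\Psi$. On the other hand, $\Psi(u)/\sqrt u$ is nonincreasing. Thus $\Psi$ is a distribution function that is Lipschitz in $\log u$. Define $X$ by $\P(X\ge x)=\Psi(\lambda^{-2x})$. It has a continuous distribution function and exponential tails.

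Fix a small $\epsilon>0$. In the sum in (b), there are $O(\log t)$ terms with $t^{-\epsilon}\le u\le t^\epsilon$. For large $t$ they have $k\ge c\log t$, so \eqref{eq:final} makes each polynomially small. By the tail bounds, the other terms contribute $O(t^{-\epsilon/2})$. This proves (b), after decreasing $\gamma$.
\end{proof}

\end{document}
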